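# The Borger–de Smit theorem in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borger and de Smit determined the Galois theory of reduced Λ-rings that are finite over the integers of a number field $K$. We determine which extensions of $K$ arise from Λ-schemes of finite type of any dimension. They are the abelian extensions on which an open subgroup of the adelic points of the *Zariski* closure of the unit group acts trivially. Consequently Borger and de Smit's form of Hilbert's twelfth problem has a negative answer unless $K$ is $\mathbb Q$ or imaginary quadratic. We also show that if $K$ has no CM subfield, then every geometric component of a Λ-scheme is birational to a finite quotient of a torus.

## 1. Introduction

Let $K$ be a number field. In this paper a **Λ-scheme** is a separated scheme $\mathcal X$ of finite type over some $O_K[1/N]$, with commuting $O_K$-endomorphisms $\psi_{\mathfrak p}$ ($\mathfrak p\nmid N$) such that $\psi_{\mathfrak p}$ reduces modulo $\mathfrak p$ to the $\mathrm N\mathfrak p$-power Frobenius. We write $X$ for the generic fibre and define $\psi_{\mathfrak a}$ multiplicatively.

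A point of $X(\bar K)$ is **torsion** if it lies in a finite set stable under almost all $\psi_{\mathfrak p}$. For $\mathbb G_m$ with $\psi_{\mathfrak p}(z)=z^{\mathrm N\mathfrak p}$, these are the roots of unity. Let $K(X_{\rm tors})$ be the field generated by the torsion points.

### Previous results

The main theorem of [BS1] concerns dimension zero. A finite étale $K$-algebra with commuting endomorphisms $\psi_{\mathfrak p}$ has an integral Λ-model if and only if the joint action of Galois and the $\psi_{\mathfrak p}$ on its points factors through a Deligne–Ribet monoid. In particular, the extensions obtainable in dimension zero are the finite abelian ones.

In [BS2] this is extended to Chebotarev dense sets of primes. It is also shown there that the periodic loci $X(\mathfrak f)$ of any Λ-scheme are finite and $\psi$-stable, so they consist of torsion points and generate abelian extensions. Question (Q1) of [BS2] asks for one Λ-scheme whose periodic loci generate all ray class fields $K(\mathfrak f)$ of a fixed type at infinity. Questions (Q2) and (Q3) are stronger forms. The answer to (Q1) is shown to be yes for $\mathbb Q$ and for imaginary quadratic fields (see also [Gu]). I know of no earlier answer for any other field, and of no general restriction on $K(X_{\rm tors})$ beyond being abelian.

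For $K=\mathbb Q$, Borger [Bo] proved that Λ-schemes have abelian Artin–Tate cohomology, and stated the expectation that they all come from toric varieties. Clauwens [Cl] had treated the affine line. Related rigidity questions, for Frobenius lifts on smooth projective varieties and for abelian backward orbits, are studied in [AWZ] and [Ex]. We do not use those results.

### New results

Let $T_K=\mathrm{Res}_{K/\mathbb Q}\mathbb G_m$, and let $Z_K\subset T_K$ be the identity component of the Zariski closure of $O_K^\times$. The group $Z_K(\mathbb A_f)$ consists of finite ideles of $K$, so it acts on $K^{\rm ab}$ through the Artin map.

**Theorem A.** *An algebraic extension $F/K$ is contained in $K(X_{\rm tors})$ for some Λ-scheme if and only if $F/K$ is abelian and some open subgroup of $Z_K(\mathbb A_f)$ acts trivially on $F$.*

No smoothness or properness is assumed, and the $\psi_{\mathfrak p}$ need not be finite or polarized.

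**Corollary B.** *Suppose $O_K^\times$ has rank $r\geq1$, and let $\mathcal X$ be a Λ-scheme. If $p_1,\dots,p_{r+2}$ are distinct, sufficiently large primes that split completely in $K$, then $K(X_{\rm tors})$ does not contain the ray class field modulo $p_1\cdots p_{r+2}$.*

*Hence, with Frobenius lifts at all or almost all primes, (Q1), (Q2) and (Q3) have negative answers for every $K$ other than $\mathbb Q$ and the imaginary quadratic fields.*

**Theorem C.** *Suppose $K$ has no CM subfield (for example, $K$ has a real place). Let $\mathcal X$ be a Λ-scheme.*

1. *$K(X_{\rm tors})$ lies in a finite extension of $K(\mu_\infty)$.*
2. *Let $X_0$ be a reduced irreducible component of $X_{\mathbb C}$, of dimension $n$. There are a finite group $G$ acting on the variety $\mathbb G_m^n$ and a $G$-invariant morphism $\pi:\mathbb G_m^n\to X_0$ such that $\mathbb G_m^n/G\to X_0$ is birational. Moreover $\psi_{\mathfrak p}(\pi(z))=\pi(z^{\mathrm N\mathfrak p})$ for almost all $\mathfrak p$ that split completely in a certain finite extension of $K$.*

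Part 2 is a birational form of Borger's expectation. It is not a classification up to isomorphism.

### Method and quoted results

We linearize the $\psi_{\mathfrak p}$ at a well-chosen torsion point. The linearizing series has exponentially bounded denominators, and its inverse extends to all of $\mathbb C^n$. A transcendence argument then shows that it satisfies a linear differential system. The monodromy of that system is virtually nilpotent, and this controls all torsion points.

Linearizing commuting maps at a repelling point goes back to Fatou and Julia (see [DS] for higher dimension). The transcendence argument follows the ideas of the Chudnovskys, André [An] and Calegari–Dimitrov–Tang [CDT]. The choice of base point comes from the theory of ordinary Frobenius lifts [Mo].

Besides class field theory and the main theorem of complex multiplication, we use the following results.

**(L)** [BS2, Theorem 1.1]. Suppose a finite étale algebra over a $p$-adic field has an order with a Frobenius lift $\psi$, and $\psi$ permutes its geometric points. Then inertia acts trivially on these points, and $\psi$ acts as Frobenius.

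**(H)** [He], based on [Wa]. Let $L$ be a number field and $\chi:G_L\to\bar{\mathbb Q}_p^\times$ a continuous character. Suppose that outside a finite set of primes $\chi$ is unramified, with Frobenius values in a fixed number field. Then there are integers $M\ge1$ and $n_\tau$, indexed by the embeddings $\tau$ of $L$, such that $\chi((b))=\prod_\tau\tau(b)^{n_\tau}$ for all totally positive $b\equiv1\bmod M$.

**(W)** [Wa]; see also [Da]. An $i\times j$ matrix whose entries are $\mathbb Q$-linearly independent $p$-adic logarithms of algebraic numbers has rank at least $ij/(i+j)$.

**(M)** Malcev theory; see [Ra, Ch. II], [CG, Ch. 5]. A discrete subgroup $\Pi$ of a simply connected nilpotent Lie group is cocompact in the smallest closed connected subgroup $\mathcal N$ containing it. The $\mathbb Z$-span $\mathfrak l$ of $\log\Pi$ is a lattice in $\operatorname{Lie}\mathcal N$, the space $\mathbb Q\mathfrak l$ is a Lie algebra, and $\log\Pi$ contains a nonzero multiple of $\mathfrak l$.

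**(S)** Artin and Weil; see [Se, Ch. II, §3]. If $K$ has no CM subfield, the character group of $T_K/Z_K$ is generated by the norm. Otherwise it is generated by the characters $\prod_{\tau\in\Psi}\tau\circ\mathrm N_{K/K_0}$, where $K_0$ is the maximal CM subfield and $\Psi$ runs over its CM types.

## 2. Torsion points and a base point

**Lemma 1.**

(a) *A point $y$ is torsion if and only if $\psi_{\mathfrak p}(y)=\sigma(y)$ for almost all $\mathfrak p$ and all Frobenius elements $\sigma$ at $\mathfrak p$. Torsion points are defined over $K^{\rm ab}$. They are preserved by Galois and by every $\psi_{\mathfrak a}$.*

(b) *If $\psi_{\mathfrak a}$ is étale at $y$ and $\psi_{\mathfrak a}(y)$ is torsion, then $y$ is torsion.*

(c) *A reduced closed subscheme of $X$ stable under almost all $\psi_{\mathfrak p}$ is the generic fibre of a Λ-scheme. This applies to each irreducible component of $X$.*

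*Proof.* (a) Enlarge a finite stable set so that it is also Galois stable. At almost all places its points are integral and have distinct reductions. Since $\psi_{\mathfrak p}(y)$ and $\sigma(y)$ have the same reduction, they are equal. By Chebotarev, every Galois element acts on the set as some $\psi_{\mathfrak p}$, so the action is abelian. Conversely, the stated condition makes the Galois orbit of $y$ stable. The last assertion follows from commutativity.

(b) For almost all $\mathfrak p$, the points $\psi_{\mathfrak p}(y)$ and $\sigma(y)$ are integral, have the same reduction, and have the same image under $\psi_{\mathfrak a}$. Also $\psi_{\mathfrak a}$ is étale at that reduction. So the two points coincide.

(c) Take the closure in $\mathcal X$ and enlarge $N$. Let $\mathcal X_i$ be the closures of the components of $X$. Then $\psi_{\mathfrak p}$ maps $\mathcal X_i$ into some $\mathcal X_j$, and it is the identity on the underlying space of the fibre at $\mathfrak p$. For almost all $\mathfrak p$ this forces $j=i$. ∎

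Until the end of §5, $\mathcal X$ is integral and $n=\dim X\geq1$.

Choose a nonempty affine open $\mathcal U\subset\mathcal X$ with an étale map $z=(z_1,\dots,z_n)$ to affine space over $O_K[1/N]$. Choose a prime $p$ that splits completely in $K$, and a prime $\mathfrak p_0\mid p$ over which $\mathcal U$ has nonempty fibre. Fix an embedding $\bar K\subset\bar{\mathbb Q}_p$ above $\mathfrak p_0$.

**Lemma 2.** *For some $d\ge1$, with $W=W(\mathbb F_{p^d})$, there is a torsion point $x\in\mathcal U(W)$ fixed by $f=\psi_{\mathfrak p_0}^d$ such that, in the coordinates $t=z-z(x)$,*
$$f(t)\equiv(t_1^{p^d},\dots,t_n^{p^d})\pmod p,\qquad df\in p^d\,\mathrm{GL}_n(W[[t]]).\tag{1}$$

*Proof.* On the $p$-adic completion of $\mathcal U$ write $\psi_{\mathfrak p_0}^*z_i=z_i^p+pg_i$. Then $d\psi_{\mathfrak p_0}=p\xi$, where the rows of $\xi$ are the forms $z_i^{p-1}dz_i+dg_i$. The Cartier operator sends the reduction of their wedge product to $dz_1\wedge\dots\wedge dz_n$. Hence $\det\xi$ is nonzero at some $\bar x\in\mathcal U(\mathbb F_{p^d})$, and therefore at its Frobenius conjugates.

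If two points of $\mathcal X(W)$ are congruent modulo $p^k$ with $k\geq1$, their images under $\psi_{\mathfrak p_0}$ are congruent modulo $p^{k+1}$. So $f$ has exactly one fixed point in each nonempty residue class of $\mathcal X(W)$. Let $x$ be the one above $\bar x$. The chain rule gives (1).

Since $df_x-1$ is invertible, $x$ is an isolated fixed point, hence algebraic. All the points $\psi_{\mathfrak a}(x)$ lie in the finite set of fixed points of $f$ in $\mathcal X(W)$, so $x$ is torsion. ∎

Put $L=K(x)$, an abelian extension of $K$. Let $X_0$ be the geometric component of $X$ through the smooth point $x$. It is defined over $L$.

Let $S$ be a finite set of rational primes containing the divisors of $Np$ and the primes ramified in $L$. We will enlarge $S$ finitely many times. We require that outside $S$ the point $x$ is a section of $\mathcal U$ and satisfies the identity in Lemma 1(a).

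Let $H$ be the monoid of ideals of $K$ that are prime to $S$ and have trivial Artin symbol in $L$. For $\mathfrak a\in H$ the map $\psi_{\mathfrak a}$ fixes $x$ and preserves $X_0$. Its expansion in $t$ has coefficients in $L$ that lie in $W$ and are integral outside $S$. Let $D_{\mathfrak a}$ be its linear part.

For an ideal $\mathfrak A$ of $L$ prime to $S$, write $\psi_{\mathfrak A}$ and $D_{\mathfrak A}$ for the objects attached to $\mathrm N_{L/K}\mathfrak A\in H$. For a prime $\mathfrak P$ of $L$, the map $\psi_{\mathfrak P}$ lifts the $\mathrm N\mathfrak P$-power Frobenius.

Let $I_k\subset W[[t]]$ be the ideal generated by the components of $f^k$. Let $Y_k$ be its zero set in the open unit polydisc over $\bar{\mathbb Q}_p$.

**Lemma 3.** *$Y_k$ is a finite $G_L$-stable set of smooth torsion points of $X_0$ at which $f^k$ is étale. A series in $W[[t]]$ vanishing on $Y_k$ lies in $I_k$. The union of the $Y_k$ is Zariski dense in $X_0$.*

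*Proof.* By (1), $W[[t]]/I_k$ is finite free over $W$ with étale generic fibre. This gives finiteness and the second assertion. The points of $Y_k$ are étale preimages of $x$, so they are algebraic, and torsion by Lemma 1(b). They lie on $X_0$ because $W[[t]]$ is a domain. Every $\psi_{\mathfrak P}$ preserves $Y_k$, so $G_L$ does too, by Lemma 1(a) and Chebotarev. Finally $I_k\subset(p,t)^k$, so $\bigcap I_k=0$, which gives density. ∎

## 3. The tangent representation

The exceptional primes in Lemma 1(a) depend on the point, because the point need not be integral. The next proof removes this dependence for the sets $Y_k$.

**Proposition 4.** *After enlarging $S$, there is a continuous abelian representation $\rho:G_L\to\mathrm{GL}_n(W)$, unramified outside $S$, with $\rho(\mathrm{Frob}_{\mathfrak P})=D_{\mathfrak P}$ for every $\mathfrak P$ outside $S$.*

*Proof.* Each $\sigma\in G_L$ acts on $Y_k$ as some $\psi_{\mathfrak P}$. Two endomorphisms of the polydisc that agree on $Y_k$ are congruent modulo $I_k$, so their linear parts agree modulo $p^{dk}$. Thus $\sigma\mapsto D_{\mathfrak P}\bmod p^{dk}$ is a well-defined homomorphism. Let $\rho$ be the limit over $k$. It suffices to find one $S$ such that, for all $k$ and all $\mathfrak P$ outside $S$, the set $Y_k$ is unramified at $\mathfrak P$ and $\psi_{\mathfrak P}$ acts on it as Frobenius.

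Enlarge $S$ so that this holds for $k=1$. Then $D_{\mathfrak P}\in\mathrm{GL}_n(W)$. So $\psi_{\mathfrak P}$ is an automorphism of the polydisc, and it permutes every $Y_k$.

Let $\mathcal X_0$ be the closure of $X_0$ in $\mathcal X\otimes O_L[1/S]$. Enlarge $S$ so that its fibres are geometrically integral, and so that $f$ is finite étale over a smooth open subset of $\mathcal X_0$ meeting every fibre.

Fix $k$ and $\mathfrak P$. Put $q=\mathrm N\mathfrak P$ and let $\varpi\in L$ be a uniformizer at $\mathfrak P$. Inside $\mathcal F=L(X_0)$, let $R$ be the local ring at the reduction of $x$, and let $O_\eta$ be the local ring at the generic point of the fibre. The ring $R$ is regular, and
$$R=R[1/\varpi]\cap O_\eta .$$
The endomorphism $\psi=\psi_{\mathfrak P}^*$ of the discrete valuation ring $O_\eta$ fixes $\varpi$. It is therefore injective and extends to $\mathcal F$. It preserves $R$.

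Since $f^{-1}(\eta)=\{\eta\}$, the ring $O_\eta$ is finite over $f^*O_\eta$, and hence over $f^{k*}O_\eta$. Let $B\subset O_\eta$ be the integral closure of $f^{k*}R$ in $\mathcal F$. Then $\psi(B)\subset B$.

For $b\in B$, the element $(\psi(b)-b^q)/\varpi$ lies in $O_\eta\cap B[1/\varpi]$. Its minimal polynomial over $f^{k*}\mathcal F$ therefore has coefficients in $f^{k*}(O_\eta\cap R[1/\varpi])=f^{k*}R$. So the element lies in $B$, and $\psi$ is a Frobenius lift on $B$.

The local rings of $X_0$ at the closed points of $Y_k$ are normal and contain $f^{k*}R$, so they contain $B$. By Zariski's main theorem and separatedness, they are localizations of $B$ at distinct primes. The values of $B$ on $Y_k$ are integral at $\mathfrak P$, because $f^k(Y_k)=\{x\}$. Hence the image of $B$ is an order, over the localization of $O_L$ at $\mathfrak P$, in the étale $L$-algebra of $Y_k$. This order inherits the Frobenius lift. Complete at $\mathfrak P$ and apply (L). ∎

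For an integer $M$ divisible by all primes in $S$, let $\mathcal B$ be the monoid of totally positive $b\in O_L$ with $b\equiv1\bmod M$. It is Zariski dense in $T_L$. We write $\psi_b$ and $D_b$ for the objects attached to $bO_L$. We enlarge $M$ whenever we enlarge $S$.

**Proposition 5.** *After a linear change of the coordinates $t$ over a number field $E\supset L$, and for suitable $S$ and $M$, the following hold.*

(a) *$D_{\mathfrak A}=\operatorname{diag}(\chi_1(\mathfrak A),\dots,\chi_n(\mathfrak A))$. For $b\in\mathcal B$ we have $\chi_i(b)=\nu_i(\mathrm N_{L/K}b)$, where $\nu_i$ is a character of $T_K/Z_K$.*

(b) *There are integers $w_i\geq1$ with $D_b=\operatorname{diag}(b^{w_i})$ for $b\in\mathcal B\cap\mathbb Z$.*

(c) *Put $w=\max w_i$. If $\mathfrak P$ lies over $\ell\notin S$, then $\ell^wD_{\mathfrak P}^{-1}$ is integral.*

*Proof.* The commuting matrices $D_{\mathfrak P}$ can be put simultaneously in block diagonal form over a number field $E$, each block being a scalar times an upper unipotent matrix. By Chebotarev, $\rho$ has the same form. By (H), its diagonal characters satisfy $\chi_i(b)=\prod_\tau\tau(b)^{n_{i\tau}}$ on $\mathcal B$.

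Choose $\pi_1,\pi_2,\ldots\in\mathcal B$ generating prime ideals above distinct rational primes that split completely in $L$. The numbers $\tau(\pi_j)$ are pairwise coprime nonunits.

Let $\beta$ be a matrix entry of the logarithm of the unipotent part of $\rho$. It is a continuous additive character with Frobenius values in $E$. By class field theory, for $M$ sufficiently divisible, we have $\beta((b))=\sum_\tau c_\tau\log_p\tau(b)$ on the group generated by $\mathcal B$.

Any $[E:\mathbb Q]+1$ of the numbers $\beta((\pi_j))$ are linearly dependent over $\mathbb Z$. Using disjoint blocks of indices, we obtain $b_1,b_2,\ldots$ with $\beta((b_j))=0$ and with all $\tau(b_j)$ multiplicatively independent. By (W), the matrix $(\log_p\tau(b_j))$ has rank $[L:\mathbb Q]$ once it has enough columns. Thus all $c_\tau$ vanish. So $\beta$ has finite image and is zero. This proves that the matrices are diagonal.

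The matrix $D_b$ depends only on the ideal $\mathrm N_{L/K}(b)$, so it is unchanged when $b$ is replaced by a $\mathrm{Gal}(L/K)$-conjugate. Hence $n_{i\tau}$ depends only on $\tau|_K$, which defines $\nu_i$. The character $\nu_i$ kills the norms of the units in $\mathcal B$. These have finite index in $O_K^\times$, so $\nu_i$ kills $Z_K$. This proves (a).

The matrix $D_{\pi_1}$ is integral outside $S$ and vanishes modulo $\pi_1$. So all $n_{i\tau}\geq0$, and $w_i=\sum_\tau n_{i\tau}$ is positive. This proves (b).

For (c), write $\mathfrak P^h=(b)$ with $b\in\mathcal B$. Every $\tau(b)$ divides $\ell^h$, so $\chi_i(\mathfrak P)$ divides $\ell^{w_i}$. ∎

We enlarge $S$ so that the change of coordinates is invertible outside $S$. Every $D_{\mathfrak a}$ with $\mathfrak a\in H$ is invertible, because $D_{\mathfrak a}^{[L:K]}=D_{\mathfrak aO_L}$.

Fix an integer $b_0>1$ in $\mathcal B$, and put $g=\psi_{b_0}$ and $\Delta=D_{b_0}$. The **weight** of a monomial with exponent $k$ is $\operatorname{wt}(k)=\sum k_iw_i$.

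## 4. The linearizing series is holonomic

By (1), all eigenvalues of $df_x$ have $p$-adic valuation $d$. So none is a product of two or more of them. There is therefore a unique $\lambda=t+\cdots\in E[[t]]^n$ with $\lambda\circ f=df_x\cdot\lambda$. For the same reason, a formal map fixing $0$ and commuting with $df_x$ is linear. Hence
$$\lambda\circ\psi_{\mathfrak a}=D_{\mathfrak a}\lambda\qquad(\mathfrak a\in H).\tag{2}$$
Let $P$ be the part of $\lambda$ of degree at most $w$. Enlarge $S$ so that $P$ is integral outside $S$.

**Proposition 6.** *The coefficients of $\lambda$ of degree at most $m$ have a common denominator of size $\exp(O(m))$.*

*Proof.* Let $v$ be a valuation of $E$ above a prime $\ell$, with $v(\ell)=1$.

*Case 1: $\ell\notin S$ and $\ell>wm$.* Choose $b\in\mathcal B\cap\mathbb Z$ that is a primitive root modulo $\ell$. Let $c$ be the coefficient of $t^k$ in $\lambda_i$, where $w<|k|\leq m$. By (2), $(b^{\operatorname{wt}(k)}-b^{w_i})c$ is a $v$-integral combination of coefficients of lower degree. The first factor is a unit, since $0<\operatorname{wt}(k)-w_i<\ell-1$. By induction, $c$ is $v$-integral.

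*Case 2: any $\ell\notin S$.* Let $\mathfrak P$ lie below $v$, and put $\psi=\psi_{\mathfrak P}$ and $D=D_{\mathfrak P}$. Work modulo terms of degree greater than $m$. Let $j_0$ be least with $\ell^{j_0}>m$.

Modulo $\ell$, the series $\psi$ has no terms of degree less than $\ell$. Hence $\psi^{j_0}\equiv0\bmod\ell$, and then $\psi^{j_0+i}\equiv0\bmod\ell^{i+1}$ for all $i\ge 0$. The series $Q=P\circ\psi-DP$ is integral of order at least $w+1$. We have
$$\lambda=P+\sum_{j\geq0}D^{-j-1}Q\circ\psi^j .$$
Indeed, the remainder after $j$ terms is $D^{-j}(\lambda-P)\circ\psi^j$, which tends to zero by Proposition 5(c).

The terms with $j<j_0$ have valuation at least $-wj_0$. The term with $j=j_0+i$ has valuation at least
$$(w+1)(i+1)-w(j_0+i+1)\geq-wj_0.$$
So the denominator at $\ell$ divides $\ell^{wj_0}\leq(\ell m)^w$.

*Case 3: $\ell\in S$.* It suffices to show that $\lambda$ has positive $v$-adic radius of convergence. Use $P(t)$ as coordinates. Then $g=\Delta+(\text{terms of degree}>w)$. This series is algebraic, hence convergent, and after rescaling the coordinates it is integral.

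Let $\lambda_{i,j}$ be the part of $\lambda_i$ of weight $j$. By (2), the coefficients of $(b_0^j-b_0^{w_i})\lambda_{i,j}$ are integral combinations of coefficients of smaller weight. So $\lambda_{i,j}$ has denominator dividing $\prod_{h=1}^{j}(b_0^h-1)$. Since $v(b_0^h-1)\leq v(h)+O(1)$, this product has valuation $O(j)$.

Combining the cases, the logarithm of a common denominator is at most $O(m)+\sum_{\ell\leq wm}w\log(\ell m)$. By Chebyshev's bound this is $O(m)$. ∎

Now take any embedding $E\to\mathbb C$. Near $x$, the map $g^{-1}$ contracts by a factor at most $b_0^{-1}+\varepsilon$. Also $\|\Delta\|=b_0^w$, and $\Delta P\circ g^{-1}-P$ has order greater than $w$. So $\Delta^jP\circ g^{-j}$ converges uniformly near $x$, and its limit is $\lambda$.

The local inverse $e$ of $\lambda$ extends, by the rule $e(\Delta^js)=g^j(e(s))$, to a holomorphic map
$$e:\mathbb C^n\to X_0(\mathbb C),\qquad e\circ D_{\mathfrak a}=\psi_{\mathfrak a}\circ e\quad(\mathfrak a\in H).\tag{3}$$
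It is a local isomorphism at $0$, so rational functions on $X_0$ pull back to meromorphic functions on $\mathbb C^n$.

**Proposition 7.** *The $\lambda_i$ and all their partial derivatives span a finite-dimensional vector space over $E(t)$.*

*Proof.* Let $\varphi$ be any of these series. By Proposition 6 and convergence, there is a constant $C$, independent of $\varphi$, with the following property. The coefficients of $\varphi$ of degree at most $m$ have a common denominator, and complex conjugates, of size at most $\exp(Cm+O_\varphi(1))$. Since $\lambda\circ e$ is the identity, the chain rule shows that $\varphi\circ e$ extends meromorphically to $\mathbb C^n$ at each embedding.

Fix $r$ with $\log r=3C+2$. At each embedding, Cartan's theorem A gives an entire function $J$ with $J(0)=1$ such that all $J\cdot(t_i\circ e)$ are entire. Choose an integer $h\geq1$ such that, at every embedding, these functions and $J$ are bounded by $\exp(h/n)$ on the polydisc of radius $r$.

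Suppose that $2h^n$ of our series, say $\varphi_j$, are linearly independent over $E(t)$. Let $\delta$ be a large integer and put $m_0=h\delta$. We seek polynomials $P_j\in O_E[t]$, of degree less than $\delta$ in each variable, such that $\Phi=\sum P_j\varphi_j$ has order at least $m_0$. There are $2m_0^n$ unknowns and at most $m_0^n$ equations. Siegel's lemma gives a nonzero solution whose coefficients have all conjugates at most $\exp(2Cm_0+o(m_0))$.

By independence $\Phi\neq0$. Let $m\geq m_0$ be its order, and let $c\neq0$ be a coefficient of degree $m$.

At each embedding choose an entire function $J'$, independent of $\delta$, with $J'(0)=1$ and all $J'\cdot(\varphi_j\circ e)$ entire. Then $J^{n\delta}J'\cdot(\Phi\circ e)$ is entire and has the same lowest homogeneous part as $\Phi$. Cauchy's estimate gives
$$\log|c|\leq(2C+1)m_0+o(m_0)-m\log r$$
at every embedding. The denominator of $c$ is at most $\exp(Cm+O(1))$. A nonzero algebraic integer has a conjugate of absolute value at least $1$, so
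$$0\leq(2C+1)m_0-(2C+2)m+o(m_0)\leq-m_0+o(m_0).$$
This is false for large $\delta$. ∎

## 5. Uniformization

Fix an embedding $\bar K\subset\mathbb C$. A basis of the space in Proposition 7 satisfies an integrable linear differential system with rational coefficients. Choose a smooth dense open $V\subset X$, defined over $K$, such that on $V_0=V\cap X_0$:

- the $t_i$ are étale coordinates;
- the system has no poles;
- the expressions of the $\lambda_i$ in the basis have no poles.

Then $\lambda$ continues analytically along every path in $V_0(\mathbb C)$. The branches of the $\lambda_i$ span a local system $\mathcal V$ of holomorphic functions, of finite rank.

**Proposition 8.** *There is a neighbourhood $\Omega$ of $x$ such that $e$ is a Galois covering over $V^+=V_0(\mathbb C)\cup\Omega$. Its group $\Gamma$ is a finitely generated group of polynomial automorphisms of $\mathbb C^n$, whose coefficients all lie in one finitely generated ring.*

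*For $\mathfrak a\in H$, the map $\alpha_{\mathfrak a}(\gamma)=D_{\mathfrak a}\gamma D_{\mathfrak a}^{-1}$ sends $\Gamma$ onto a subgroup of index $\deg(\psi_{\mathfrak a}|_{X_0})$.*

*Proof.* **Extension across $x$.** Let $\phi$ be $g$ or an iterate of $f$. On $V_0\cap\phi^{-1}V_0$, the local system $\phi^*\mathcal V$ has rank at most that of $\mathcal V$. It contains the $\lambda_i$ near $x$, because $\lambda\circ\phi$ is an invertible linear transform of $\lambda$. Passing to a dense Zariski open subset is surjective on fundamental groups, so it contains all branches. Hence $\phi^*\mathcal V=\mathcal V$.

By Lemma 3, some $Y_k$ contains a point $y\in V_0$. The map $f^k$ takes a small ball around $y$ isomorphically onto a neighbourhood $\Omega$ of $x$. So on $\Omega\cap V_0$ the system $\mathcal V$ is given by a finite-dimensional space $\mathcal V_x$ of functions holomorphic on all of $\Omega$. Thus $\mathcal V$ extends to $V^+$.

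**Monodromy.** The space of germs $\mathcal V_x$ is stable under $g^*$. In the coordinates $\lambda$, the operator $g^*$ multiplies terms of weight $j$ by $b_0^j$. A nonzero polynomial in $g^*$ kills $\mathcal V_x$, so $\mathcal V_x$ consists of polynomials in $\lambda$.

Continuation along a loop in $V^+$ based at $x$ therefore changes $\lambda$ into $\gamma\circ\lambda$, with $\gamma$ polynomial. Composition of loops corresponds to composition of these maps. So they form a group $\Gamma$ of polynomial automorphisms. It is finitely generated, because $\pi_1(V_0(\mathbb C))$ is finitely generated and surjects onto $\pi_1(V^+)$. It acts linearly on $\mathcal V_x$, which contains the coordinates. This gives the assertion about coefficients.

**The covering.** By analytic continuation every branch of $\lambda$ is a section of $e$, and $e\circ\gamma=e$ for $\gamma\in\Gamma$. Over a ball in $V^+$, the image of a branch is open and closed in the preimage of the ball. It is therefore a connected component of that preimage.

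So the union of the images of all branches is open and closed in $e^{-1}(V^+)$. The latter set is connected, since it contains the complement of a proper analytic subset of $\mathbb C^n$. Hence $e$ is a covering over $V^+$. Its fibre over $x$ is $\Gamma\cdot0$, so it is Galois with group $\Gamma$.

By (3), $\alpha_{\mathfrak a}(\gamma)$ preserves $e$, so it lies in $\Gamma$. For general $s$, the fibre of $\psi_{\mathfrak a}|_{X_0}$ over $e(s)$ lies in $V_0$. That fibre is thus the set of $\Gamma$-orbits in $D_{\mathfrak a}^{-1}\Gamma s$, and this set has $[\Gamma:\alpha_{\mathfrak a}\Gamma]$ elements. ∎

Let $U$ be the unipotent group of polynomial maps $\gamma$ such that each $\gamma_i(s)-s_i$ contains only monomials of weight less than $w_i$.

**Proposition 9.** *The group $\Pi=\Gamma\cap U$ is discrete in $U$ and has finite index in $\Gamma$.*

*Proof.* Suppose $s^k$ occurs in $\gamma_i$ with coefficient $c\neq0$, where $\gamma\in\Gamma$. For $b\in\mathcal B\cap\mathbb Z$, its coefficient in $\alpha_b(\gamma)_i$ is $c\,b^{w_i-\operatorname{wt}(k)}$. If $\operatorname{wt}(k)>w_i$, then adjoining $1/c$ to the coefficient ring makes infinitely many rational primes invertible. This is impossible in a finitely generated subring of $\mathbb C$. So $\operatorname{wt}(k)\leq w_i$.

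Put $\alpha=\alpha_{b_0}$. It follows that $\bar\gamma=\lim_{j\to\infty}\alpha^{-j}(\gamma)$ exists. It is obtained by keeping the terms of weight $w_i$ in $\gamma_i$, so $\bar\gamma(0)=0$. The map $\gamma\mapsto\bar\gamma$ is an $\alpha$-invariant homomorphism with kernel $\Pi$. Hence $\alpha(\gamma)\gamma^{-1}\in\Pi$.

The group $\Gamma$ acts freely on the closed discrete set $\Gamma\cdot0=e^{-1}(x)$, so $\Pi$ is discrete. Let $\mathcal N\subset U$ be as in (M). Since $\alpha(\Pi)\subset\Pi$, we have $\alpha(\mathcal N)=\mathcal N$ by dimension.

Therefore $\alpha^{-j}(\gamma)\in\mathcal N\gamma$ for all $j$, and in the limit $\bar\gamma\in\mathcal N\gamma$. This gives $\Gamma\cdot0\subset\mathcal N\cdot0$. As $\Pi\backslash\mathcal N$ is compact, one compact set meets every $\Pi$-orbit in $\Gamma\cdot0$. So there are finitely many such orbits. ∎

Let $\mathfrak l$ be the lattice in (M). Put $\mathfrak n=\mathbb Q\mathfrak l$ and $\Pi_{\mathbb Q}=\exp\mathfrak n$. Each $D_{\mathfrak a}$ commutes with $\Delta$, so it normalizes $U$. Thus $\alpha_{\mathfrak a}$ maps $\Pi$ and $\mathfrak l$ into themselves, and it is an automorphism of $\mathfrak n$ and of $\Pi_{\mathbb Q}$.

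Define
$$X'=\bigcap_{\mathfrak a}\psi_{\mathfrak a}^{-1}(X\smallsetminus V),$$
where $\mathfrak a$ runs over all ideals of $K$ prime to $S$. This is a closed subset of $X$ of dimension less than $n$, stable under almost all $\psi_{\mathfrak p}$.

**Lemma 10.** *Every torsion point of $X_0$ outside $X'$ lies in $e(\Pi_{\mathbb Q}\cdot0)$.*

*Proof.* First let $y=e(s)$ be a torsion point in $V_0$. We show that $s\in\Pi_{\mathbb Q}\cdot0$.

By Lemma 1(a), $\psi_b(y)=y$ for some integer $b>1$ in $\mathcal B$, for instance a suitable power of a large prime. So all $D_b^js$ lie in $\Gamma s$, and two of them lie in the same $\Pi$-orbit. Replacing $s$ by some $D_b^js$ and $b$ by a power, we may assume $D_bs=\gamma s$ with $\gamma\in\Pi$.

The eigenvalues of $\alpha_b$ on $\mathfrak n$ are positive powers of $b$. By induction along the lower central series, there is therefore $v\in\Pi_{\mathbb Q}$ with $\alpha_b(v)=\gamma v$. Then $D_b$ fixes $v^{-1}s$. So $v^{-1}s=0$, as required.

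Now let $y\in X_0\smallsetminus X'$ be torsion, and choose $\mathfrak a$ with $\psi_{\mathfrak a}(y)\in V$. Multiplying $\mathfrak a$ by a large prime replaces this point by a Galois conjugate, which still lies in $V$. By Chebotarev we may thus assume $\mathfrak a\in H$.

Choose $s_j\in\mathbb C^n$ with $e(s_j)\to y$. Then $e(D_{\mathfrak a}s_j)\to\psi_{\mathfrak a}(y)\in V_0$. So $\gamma_jD_{\mathfrak a}s_j$ converges for suitable $\gamma_j\in\Gamma$. Since $\alpha_{\mathfrak a}\Gamma$ has finite index, along a subsequence we have $\gamma_j=\gamma\,\alpha_{\mathfrak a}(\gamma_j')$ with $\gamma$ fixed. Then $\gamma_j's_j$ converges to some $s$ with $e(s)=y$. By the first case $D_{\mathfrak a}s\in\Pi_{\mathbb Q}\cdot0$, and hence $s\in\Pi_{\mathbb Q}\cdot0$. ∎

## 6. Proof of Theorem A and Corollary B

### Necessity

We show by induction on $\dim X$ that an open subgroup of $Z_K(\mathbb A_f)$ fixes $X_{\rm tors}$. In dimension zero there are only finitely many points. In general, Lemma 1(c) reduces us to the situation of §§2–5, and the induction hypothesis applies to $X'$.

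Every torsion point outside $X'$ is conjugate to one on $X_0$. Conjugate torsion points have the same stabilizer, since the Galois action is abelian. So by Lemma 10 it suffices to treat the torsion points $y=e(v\cdot0)$ with $v\in\Pi_{\mathbb Q}$. We claim that they are all fixed by
$$Z_K(\mathbb A_f)\cap\mathrm N_{L/K}\{u\in\widehat O_L^\times:u\equiv1\bmod M\}.$$
This is an open subgroup of $Z_K(\mathbb A_f)$, and it does not depend on $y$.

The operators $\alpha_b$, for $b\in\mathcal B$, act diagonally on $\operatorname{Lie}U$ through monomials in the $\chi_i(b)^{\pm1}$. So they act on $\mathfrak n\otimes\mathbb C\subset\operatorname{Lie}U\otimes_{\mathbb R}\mathbb C$ through such monomials and their complex conjugates. By Proposition 5(a), $b\mapsto\alpha_b$ extends to an algebraic representation $\theta:T_L\to\mathrm{GL}(\mathfrak n)$ that factors through the norm map to $T_K/Z_K$. It is defined over $\mathbb Q$ because $\mathcal B$ is Zariski dense.

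By (3), $\psi_b(y)=e(\alpha_b(v)\cdot0)$. The element $\log(\alpha_b(v)v^{-1})$ is a polynomial with rational coefficients in the entries of $\theta(b)$, and this polynomial vanishes at the identity matrix. By (M), there is thus an integer $M_y\ge 1$ such that
$$\theta(b)\equiv1\bmod M_y\operatorname{End}(\mathfrak l)\ \Longrightarrow\ \alpha_b(v)\in\Pi v\ \Longrightarrow\ \psi_b(y)=y.\tag{4}$$

Let $u\in\widehat O_L^\times$ satisfy $u\equiv1\bmod M$ and $\mathrm N_{L/K}u\in Z_K(\mathbb A_f)$. Then $\theta(u)=1$. Choose $b\in\mathcal B$ congruent to $u$ modulo a sufficiently divisible integer, depending on $y$. Then:

- $\theta(b)\equiv1\bmod M_y$, by continuity at the primes dividing $M_y$;
- $b$ is prime to the exceptional primes of $y$ in Lemma 1(a), so $\psi_b$ acts on $y$ as the Artin symbol of the ideal $(b)$;
- this symbol equals $\mathrm{Art}_L(u)^{-1}$ on $L(y)$, by Artin reciprocity.

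By (4), $\mathrm{Art}_L(u)$ fixes $y$. Its restriction to $K^{\rm ab}$ is $\mathrm{Art}_K(\mathrm N_{L/K}u)$. This proves the claim.

### Sufficiency

This direction is classical complex multiplication. Compare Wei's description of the fields it generates [Mi, §14].

It suffices to find a Λ-scheme $\mathcal X_1$ and an open subgroup $\mathcal W\subset\widehat O_K^\times$ such that every $u\in\mathcal W$ fixing $X_{1,\rm tors}$ lies in $Z_K(\mathbb A_f)$. Indeed, let $F$ satisfy the condition of the theorem. Shrink $\mathcal W$ so that $\mathcal W\cap Z_K(\mathbb A_f)$ fixes $F$, and let $K'$ be the finite abelian extension fixed by $\mathrm{Art}(\mathcal W)$. Then
$$F\subset K'\cdot K(X_{1,\rm tors}).\tag{5}$$
Take the disjoint union of $\mathcal X_1$ and $\operatorname{Spec}O_{K'}[1/N]$, with Artin symbols as Frobenius lifts on the latter.

If $K$ has no CM subfield, then $\mathcal X_1=\mathbb G_m$ works, by (S). Together with necessity and (5), this also proves Theorem C(1).

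Otherwise, let $\Psi$ be a CM type of $K_0$, with reflex $(E',\Phi)$. The reflex field of $\Phi$ lies in $K$. The reflex norm $\mathrm N_\Phi:T_K\to T_{E'}$ has the character in (S) attached to $\Psi$ as one of its components.

Take an abelian variety $A/\bar K$ of type $(O_{E'},\Phi)$, with a compatible polarization and a basis of $A[3]$. This object has no nontrivial automorphisms. So the disjoint union of its finitely many non-isomorphic $G_K$-conjugates descends to a variety $\mathcal A$ over $K$.

The main theorem of complex multiplication [Sh, Theorem 18.6] says the following. If $\sigma|_{K^{\rm ab}}=\mathrm{Art}(s)$, there is an $E'$-linear quasi-isogeny $\phi:A\to\sigma A$, respecting polarizations up to a positive rational factor, with $\phi(\mathrm N_\Phi(s)^{-1}a)=\sigma a$ on the adelic Tate module.

If $s$ is a unit idele with $\mathrm N_\Phi(s)\equiv1\bmod3$, then $\phi$ is an isomorphism of our objects. In that case $\sigma$ acts on the points of finite order of $\mathcal A$ by $\mathrm N_\Phi(s)^{-1}$. Taking $s=1$ shows that these points are defined over $K^{\rm ab}$.

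If $\sigma$ is a Frobenius element at a good prime $\mathfrak p$, and $s$ is a corresponding uniformizer, then the maps $\phi$ are isogenies. They combine to an endomorphism $\psi_{\mathfrak p}$ of $\mathcal A_{\bar K}$ that acts as the Artin symbol on points of order prime to $\mathrm N\mathfrak p$. Points of order prime to any given integer are Zariski dense, in the generic and in the special fibres. Hence the $\psi_{\mathfrak p}$ are defined over $K$, commute, and lift Frobenius.

Let $\mathcal X_1$ be the disjoint union of the abelian schemes extending these $\mathcal A$, over all $\Psi$. A unit idele close to $1$ that fixes $X_{1,\rm tors}$ is killed by every $\mathrm N_\Phi$. By (S), it lies in $Z_K(\mathbb A_f)$. This proves Theorem A. ∎

### Proof of Corollary B

The torus $Z_K$ has positive dimension and splits over each $\mathbb Q_{p_i}$. So $Z_K(\mathbb Q_{p_i})$ contains an element of order $2$. For large $p_i$, these elements lie in the open subgroup fixing $X_{\rm tors}$. They generate a group $(\mathbb Z/2)^{r+2}$ that injects into $(O_K/p_1\cdots p_{r+2})^\times$.

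The kernel of the map from the latter group to the ray class group is the image of $O_K^\times$. That image is generated by $r+1$ elements, so it cannot contain $(\mathbb Z/2)^{r+2}$. Hence some Galois element fixes $X_{\rm tors}$ and acts nontrivially on the ray class field. ∎

## 7. Proof of Theorem C(2)

We may assume that $\mathcal X$ is integral and $n\geq1$. The geometric components are conjugate, and the embedding in §5 was arbitrary. So it suffices to treat the component $X_0$ of §2. By (S), $\chi_i(b)=\mathrm N_{L/\mathbb Q}(b)^{n_i}$ for some integers $n_i$.

**Step 1: all $n_i$ equal $1$.** We use canonical coordinates, as in [Mo]. Let $\breve W=W(\bar{\mathbb F}_p)$, with Frobenius $\sigma$. By the uniqueness of fixed points in the proof of Lemma 2, $\psi_{\mathfrak p_0}(x)=\sigma(x)$. So, in the original coordinates $t$, the map $\psi_{\mathfrak p_0}$ induces a $\sigma$-semilinear lift $\phi$ of absolute Frobenius on $\breve W[[t]]$ that preserves the ideal $(t)$. Its linear part is $p$ times an invertible matrix. By Lang's theorem, a linear change of coordinates makes this matrix the identity.

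We solve $\phi(u_i)=(1+u_i)^p-1$ for new coordinates $u_i$, degree by degree. The error is always divisible by $p$. Adding a form $c$ of degree $j\geq2$ to $u_i$ changes the error in that degree by $p^j\sigma(c)-pc$. This expression takes every value divisible by $p$, so the error can be removed.

In these coordinates $Y_k=\{1+u\in\mu_{p^{dk}}^n\}$. By the construction of $\rho$, inertia at our place above $p$ acts through $\rho$ as the scalar cyclotomic character. But $\chi_i$ is the $n_i$-th power of the cyclotomic character, up to a character of finite order. So $n_i=1$.

All weights $w_i$ are now equal. Hence $\Gamma$ is affine, and $\Pi$ is a discrete group of translations. Put $\mathbb T=\mathbb C^n/\Pi$ and $G=\Gamma/\Pi$, and let $\pi:\mathbb T\to X_0(\mathbb C)$ be induced by $e$. For a prime $\mathfrak P=(b)$ with $b\in\mathcal B$ and $q=\mathrm N\mathfrak P$, we have
$$\psi_{\mathfrak P}\circ\pi=\pi\circ[q].\tag{6}$$
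By Proposition 8, $\psi_{\mathfrak P}$ has degree $q^{\operatorname{rk}\Pi}$ on $X_0$. It reduces to Frobenius, so its degree is at least $q^n$. Thus $\operatorname{rk}\Pi\geq n$.

The finite $G$-cover $Y=\pi^{-1}(V_0)$ of $V_0$ is algebraic by the Riemann existence theorem. By (6), $[q]$ is a rational self-map of $Y$. Rational functions on $Y$ are algebraic over $\mathbb C(X_0)$, so they extend meromorphically to $\mathbb T$.

**Step 2: a smooth compactification of $Y$ has trivial Albanese variety $A$.** The Albanese map $a:Y\to A$ extends meromorphically to $\mathbb T$, hence holomorphically, because $A$ is a complex torus. So the rational map $a\circ[q]-q\,a$ is zero on first homology, and is therefore constant.

The cover $Y$, its $G$-action, and $a$ are defined over a number field $L'\supset L$. At almost all primes they have good reduction, the reduced cover is geometrically irreducible, and its image generates the reduction of $A$. Choose such a $\mathfrak P=(b)$ that splits completely in $L'$.

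By normality, the lift $[q]$ of $\psi_{\mathfrak P}$ to the étale cover extends to the special fibre. There it is a lift of Frobenius, so it equals Frobenius followed by an element of $G$. On the reduction of $A$, multiplication by $q$ is therefore Frobenius followed by an automorphism. Comparing degrees gives $q^{2\dim A}=q^{\dim A}$. So $A=0$.

**Step 3: $\mathbb T$ is an algebraic torus.** By Step 2 and the residue sequence, every class in $H^1(Y,\mathbb Z)$ is the winding class of an algebraic unit on $Y$. Given $\xi\in\operatorname{Hom}(\Pi,\mathbb Z)=H^1(\mathbb T,\mathbb Z)$, let $\varepsilon$ be a unit with class $\xi|_Y$. It is meromorphic on $\mathbb T$ and has winding number zero around every divisor of $\mathbb T$. So it is holomorphic and nowhere zero. Normalize it by $\varepsilon(0)=1$.

The rational function $(\varepsilon\circ[q])/\varepsilon^q$ has a holomorphic logarithm, so it is constant, equal to $1$. Hence the entire function $\log\varepsilon$ on $\mathbb C^n$ that vanishes at $0$ satisfies $\log\varepsilon(qs)=q\log\varepsilon(s)$. It is therefore linear.

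Thus every homomorphism $\Pi\to\mathbb Z$ extends to a $\mathbb C$-linear form on $\mathbb C^n$. A basis of $\Pi$ is therefore linearly independent over $\mathbb C$. Since $\operatorname{rk}\Pi\geq n$, it is a basis of $\mathbb C^n$.

The units attached to the dual basis give an isomorphism $\mathbb T\cong(\mathbb C^\times)^n$. Its restriction to $Y$ is algebraic and injective, hence an open immersion. So $\pi:\mathbb G_m^n\to X_0$ is both rational and holomorphic, and is a morphism. The group $G$ acts by translations composed with group automorphisms, hence algebraically, and $Y/G=V_0$.

Finally, (6) gives the formula for $\psi_{\mathfrak p}$ whenever $\mathfrak p$ is prime to $M$ and splits completely in the narrow ray class field of $L$ modulo $M$. ∎

## References

- [An] Y. André, *G-functions and geometry*, Vieweg, 1989.
- [AWZ] P. Achinger, J. Witaszek, M. Zdanowicz, *Global Frobenius liftability I*, arXiv:1708.03777.
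- [Bo] J. Borger, *Λ-rings and the field with one element*, arXiv:0906.3146.
- [BS1] J. Borger, B. de Smit, *Lambda actions of rings of integers*, arXiv:1105.4662.
- [BS2] J. Borger, B. de Smit, *Explicit class field theory and the algebraic geometry of Λ-rings*, arXiv:1809.02295.
- [CDT] F. Calegari, V. Dimitrov, Y. Tang, *The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$*, arXiv:2408.15403.
- [CG] L. Corwin, F. Greenleaf, *Representations of nilpotent Lie groups and their applications, Part I*, Cambridge, 1990.
- [Cl] F. Clauwens, *Commuting polynomials and λ-ring structures on $\mathbb Z[x]$*, J. Pure Appl. Algebra 95 (1994).
- [Da] S. Dasgupta, *Ranks of matrices of logarithms of algebraic numbers I*, arXiv:2303.02037.
- [DS] T.-C. Dinh, N. Sibony, *Sur les endomorphismes holomorphes permutables de $\mathbb P^k$*, Math. Ann. 324 (2002).
- [Ex] *Exceptional maps and abelian points in backward orbits*, arXiv:2609.24701.
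- [Gu] L. Gurney, *Elliptic curves with complex multiplication and Λ-structures*, arXiv:1710.08674.
- [He] G. Henniart, *Représentations ℓ-adiques abéliennes*, Séminaire de Théorie des Nombres, Paris 1980–81, Birkhäuser, 1982.
- [Mi] J. S. Milne, *Abelian varieties with complex multiplication (for pedestrians)*, arXiv:math/9806172.
- [Mo] S. Mochizuki, *A theory of ordinary $p$-adic curves*, Publ. RIMS 32 (1996).
- [Ra] M. S. Raghunathan, *Discrete subgroups of Lie groups*, Springer, 1972.
- [Se] J.-P. Serre, *Abelian ℓ-adic representations and elliptic curves*, Benjamin, 1968.
- [Sh] G. Shimura, *Abelian varieties with complex multiplication and modular functions*, Princeton, 1998.
- [Wa] M. Waldschmidt, *Transcendance et exponentielles en plusieurs variables*, Invent. Math. 63 (1981).
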